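# Finite generation and strong regularity in mixed characteristic

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Unless stated otherwise, $(R,\mathfrak m,k)$ is a complete normal local domain of mixed characteristic $(0,p)$ with $F$-finite residue field. Its dimension is $d$, its fraction field is $K$, and $R^+$ is its integral closure in an algebraic closure $\overline K$. The remaining terminology is in §2.

In characteristic $p$, Aberbach [Ab] singles out the equivalence of the three forms of $F$-regularity as a central problem. His Theorem 2.3, which extends work of Hochster and Huneke [HH], shows that strong $F$-regularity can be read off from $R^+$: every element of small enough order generates a free direct summand. This condition makes sense in mixed characteristic, where we call it *strong $+$-regularity*. It holds whenever some pair $(R,\Delta)$ is BCM-regular in the sense of Ma and Schwede (Proposition 2.4).

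We consider two questions about it. Are the symbolic algebras of a strongly regular ring finitely generated? Does strong regularity follow from weak regularity of all localizations? In characteristic $p$, Aberbach, Huneke and Polstra [AHP] conjectured a positive answer to the first and showed that it gives a positive answer to the second (see also [DST]). In mixed characteristic, finite generation has come from the minimal model program, in dimension three for $p>5$ [BMP, TY] and in special situations in dimension four [HW]. Our main result covers every dimension and every $p$.

**Theorem 4.2.** *Let $R$ be strongly $+$-regular. For any Weil divisors $D_1,\dots,D_\ell$, the $R$-algebra*
$$\bigoplus_{a\in\mathbb N^\ell}R(a_1D_1+\dots+a_\ell D_\ell)$$
*is finitely generated. When $\ell=1$, it is module-finite over its subalgebra generated in degrees at most $N_0$, where $N_0$ depends on $R$ but not on the divisor.*

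Thus flips exist in all dimensions when the base of the contraction is strongly $+$-regular (Corollary 4.3). The theorem also applies to flat extensions of regular rings with Gorenstein $F$-rational closed fiber (Corollary 4.4).

We then obtain a mixed characteristic form of the implication from $F$-regularity to strong $F$-regularity.

**Theorem 5.2.** *Suppose that $\widehat{R_{\mathfrak q}}$ is weakly BCM-regular for every prime $\mathfrak q$ containing $p$, and that the anticanonical algebra of $R$ is finitely generated at every prime not containing $p$. Then $R$ is strongly $+$-regular.*

The second hypothesis concerns only characteristic zero, and holds for example if $R[1/p]$ is $\mathbb Q$-Gorenstein. We do not know whether it can be omitted. We make no claim about rings that are weakly regular only at the maximal ideal.

The proof of Theorem 4.2 compares the determinant of a root of a homogeneous element with the number of free summands in an extension containing that root. We find the summands in a perfectoid extension, and then approximate them $p$-adically inside a module of finite rank, where determinants make sense.

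Counting free summands is the idea behind the $F$-signature, whose positivity is due to Aberbach and Leuschke [AL]. Using the perfectoidization over a Noether normalization in place of $R^{1/q}$ is an idea of Cai, Lee, Ma, Schwede and Tucker [CLMST]. The plan of §5 follows [AHP], with Bhatt's vanishing theorems replacing their local cohomology bounds.

## §2. Background for splitting in $R^+$

For a Weil divisor $D$, put $R(D)=\{z\in K:\operatorname{div}z+D\ge0\}$, including $0$. Given $D_1,\dots,D_\ell$ and $a\in\mathbb N^\ell$, write $|a|=\sum a_i$ and $a\cdot D=\sum a_iD_i$. The *symbolic algebra* of these divisors is
$$S=\bigoplus_a S_a\subseteq K[t_1,\dots,t_\ell],\qquad S_a=R(a\cdot D)\,t^a .$$
Up to isomorphism it depends only on the divisor classes. We fix an effective canonical divisor $K_R$ and put $\omega=R(K_R)$. The symbolic algebra of $-K_R$ is the *anticanonical algebra*.

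An *order function* is a $\mathbb Q$-valued valuation of $\overline K$ that is discrete on $K$, nonnegative on $R$ and positive on $\mathfrak m$. An element $c\in R^+$ *splits* if some $R$-linear map $R^+\to R$ sends $c$ to $1$. Let $\eta$ generate the socle of the injective hull $E=H^d_{\mathfrak m}(\omega)$ of $k$. By Matlis duality, $c$ splits if and only if $c\otimes\eta\ne0$ in $R^+\otimes_RE$.

We call $R$ *strongly $+$-regular* if for each order function $v$ there is $\nu>0$ such that every $c\in R^+$ with $v(c)<\nu$ splits. For a complete local domain of characteristic $p$, this says that $0^*_E=0$, by [Ab, Theorem 2.3].

We use the following standard facts on perfectoid rings [CS, §2.1], [Sc, §3].

- A perfectoid ring $B$ is $p$-adically complete. Its tilt $B^\flat$ is perfect, and the multiplicative map $\sharp:B^\flat\to B$ induces a surjective ring map $B^\flat\to B/pB$.
- The $p$-adic completion $\widehat{R^+}$ is perfectoid.
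- Products, $p$-completed localizations, and completions along finitely generated ideals containing $p$ preserve perfectoid rings.
- For a perfectoid field $\mathbf L$, tilting is a degree-preserving equivalence between finite étale algebras over $\mathbf L$ and over $\mathbf L^\flat$.

Two deeper results are needed. The second is used only in §5.

**Theorem 2.1** [BS, Theorem 10.9 and Corollary 8.14]. *Let $P$ be perfectoid and $g\in P$. Let $P'$ be a finite, finitely presented $P$-algebra that is étale after inverting $g$. There is a perfectoid $P'$-algebra $P'_{\rm perfd}$ that is initial among perfectoid $P'$-algebras, and $P'[1/g]\cong P'_{\rm perfd}[1/g]$.*

**Theorem 2.2** [Bh], [BMP, §3]. *Let $Y$ be an integral scheme that is projective, surjective and generically finite over $\operatorname{Spec}R$. Let $\mathcal L$ be an ample line bundle on $Y$, and let $Y^+$ be the normalization of $Y$ in $\overline K$. Then:*

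1. *$R^+/p\to R\Gamma(Y^+,\mathcal O/p)$ is an isomorphism;*
2. *$H^i(Y^+,\mathcal L^a/p)=0$ for $i>0$ and $a\ge0$;*
3. *$H^i_{\mathfrak m}(R\Gamma(Y^+,\mathcal L^{-1}))=0$ for $i<d$.*

Big Cohen–Macaulay algebras are taken to be balanced. Perfectoid big Cohen–Macaulay $R^+$-algebras exist [An]. Following [CLMST], $R$ is *weakly BCM-regular* if $R\to B$ is pure for every such algebra $B$. Such a ring is Cohen–Macaulay.

Suppose that $\Delta\ge0$ and $n(K_R+\Delta)=\operatorname{div}f$. Then $f^{1/n}\omega\subseteq R^+$. The pair $(R,\Delta)$ is (perfectoid) *BCM-regular* [MS] if the induced map $E\to H^d_{\mathfrak m}(B)$ is injective for every such $B$.

The next lemma is a known construction of Gabber. We include the proof for convenience.

**Lemma 2.3.** *Let $B_0$ be a perfectoid big Cohen–Macaulay $R^+$-algebra, $M$ a finite $R$-module, and $\xi\in B_0\otimes M$. Suppose that $\xi$ is killed by elements $c_j\in R^+$ with $v(c_j)\to0$ for some order function $v$. Then $B_0$ maps to a perfectoid big Cohen–Macaulay $R^+$-algebra $B$ such that $\xi$ becomes zero in $B\otimes M$.*

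*Proof.* Put $B_1=\prod_jB_0$ and $c=(c_j)\in B_1$. Let $B$ be the $\mathfrak m$-adic completion of $B_1[1/c]$, which is perfectoid. Since $M$ is finitely presented, $c$ kills $\xi$ in $B_1\otimes M$, so $\xi$ becomes zero over $B$.

Every system of parameters is a possibly improper regular sequence on $B_1[1/c]$. By [BH, Corollary 8.5.3], it remains to show that $\mathfrak mB_1[1/c]$ is a proper ideal. If not, there is $s$ with $c_j^s\in\mathfrak mB_0$ for all $j$. Over a complete local domain, expansion to a big Cohen–Macaulay algebra followed by contraction stays within the integral closure [Ho]. Applied to $R[c_j]$, this gives $s\,v(c_j)\ge v(\mathfrak m)>0$ for all $j$, a contradiction. ∎

**Proposition 2.4.** *If $(R,\Delta)$ is BCM-regular for some $\Delta$, then $R$ is strongly $+$-regular.*

*Proof.* Suppose that elements $c_j$ do not split and $v(c_j)\to0$. Fix $B_0$ as above. The image of $\eta$ in $H^d_{\mathfrak m}(B_0)$ is killed by every $c_j$, because the map factors through $R^+\otimes E$. This image lies in the submodule $B_0/(\mathbf x)B_0$ for some system of parameters $\mathbf x$. By Lemma 2.3 with $M=R/(\mathbf x)$, it vanishes in some $H^d_{\mathfrak m}(B)$. This contradicts BCM-regularity. ∎

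## §3. Splitting in perfectoid extensions

In this section and the next, $R$ is strongly $+$-regular. We show that, up to an arbitrarily small $p$-adic error, every finite extension of $R$ has a module in which a fixed proportion of the rank splits off.

Choose a Cohen ring $W\subseteq R$ with residue field $k$, and a system of parameters $x_1=p,x_2,\dots,x_d$. Then $R$ is finite over $A=W[[x_2,\dots,x_d]]$. Let $x_{d+1},\dots,x_r\in W$ lift a $p$-basis of $k$, and put
$$A_e=A[x_1^{1/p^e},\dots,x_r^{1/p^e}],\qquad A_\infty=\bigcup_eA_e .$$
The ring $A_e$ is free of rank $p^{er}$ over $A$. It is regular local, with parameters $x_1^{1/p^e},\dots,x_d^{1/p^e}$ and residue field $k^{1/p^e}$.

The maximal-ideal-adic valuations of the $A_e$, scaled so that $p$ has value $1$, define a valuation $\operatorname{ord}$ on $A_\infty$. The $p$-adic completion $P$ of $A_\infty$ is perfectoid. The completion $\mathbf L$ of $\operatorname{Frac}A_\infty$ for $\operatorname{ord}$ is a perfectoid field, since Frobenius is surjective on its valuation ring modulo $p$.

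An *$A$-order* is an extension of $\operatorname{ord}|_A$ to $\overline K$. These are order functions, and they form finitely many orbits under $\operatorname{Aut}(\overline K/K)$. That group preserves splitting. We may therefore fix $0<\nu\le1$ such that $c\in R^+$ splits whenever $v(c)<\nu$ for some $A$-order $v$. Put
$$\sigma=(\nu/2d)^d .$$

Now let $T\subseteq R^+$ be a finite extension of $R$, of rank $\tau$ over $A$. Let $c\in T$ satisfy $v(c)<\nu/4$ for every $A$-order $v$. Choose $0\ne g_0\in A$ with $T[1/g_0]$ étale over $A[1/g_0]$, and put $B=(T\otimes_AP)_{\rm perfd}$.

**Lemma 3.1.** *There are $\alpha_1,\dots,\alpha_\tau\in B$ with the following property. If $a_1,\dots,a_\tau\in A_\infty$ and $\min_j\operatorname{ord}a_j<\nu/2$, then some $R$-linear map $B\to R$ sends $c\sum a_j\alpha_j$ to a unit.*

*Proof.* The algebra $\mathbf M=T\otimes_A\mathbf L$ is a product of perfectoid fields $\mathbf L_i$, of total degree $\tau$ over $\mathbf L$. Write $\operatorname{ord}_i$ for their valuations and $\operatorname{ord}=\min_i\operatorname{ord}_i$, and use the same notation on the tilts. The ring $\mathcal O_{\mathbf M}=\prod\mathcal O_{\mathbf L_i}$ is perfectoid, so Theorem 2.1 gives a map $B\to\mathcal O_{\mathbf M}$.

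We first show that if $z\in B$ and $\operatorname{ord}_iz<\nu$ for some $i$, then an $R$-linear map $B\to R$ sends $z$ to a unit. The subfield of $\mathbf L_i$ generated by $T$ and $A_\infty$ is dense, and is algebraic over $\operatorname{Frac}T$. Embed it in $\overline K$ over $T$, and extend its valuation to an $A$-order $v$. This gives a map $T\otimes_AP\to\widehat{R^+}$, hence a $T$-algebra map $\iota:B\to\widehat{R^+}$.

We now have two maps from $B$ to the $v$-adic completion of $\overline K$, one through $\mathbf L_i$ and one through $\iota$. They agree on $T\otimes_AP$, so they agree on $B$, as one sees by inverting $g_0$. Thus $\iota(z)=z_0+pz_1$ with $z_0\in R^+$ and $v(z_0)<\nu$. A map $R^+\to R$ sending $z_0$ to $1$ extends to $\widehat{R^+}$ and sends $\iota(z)$ to a unit. The same argument shows that $\operatorname{ord}_ic<\nu/4$ for every $i$.

Next, the image of $B^\flat$ spans $\mathbf M^\flat$ over $\mathbf L^\flat$. Indeed, its span is a finite étale subalgebra, so it is the tilt of a subalgebra $\mathbf M'\subseteq\mathbf M$. Every element of $B$ is a convergent sum $\sum p^nb_n^\sharp$, and $\mathbf M'$ is closed. Hence $\mathbf M'$ contains the image of $B$. In particular it contains $T$, so $\mathbf M'=\mathbf M$.

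Choose $b_1,\dots,b_\tau\in B^\flat$ mapping to a basis of $\mathbf M^\flat$. Norms on a finite-dimensional space over a complete field are equivalent. So there is a constant $H$ with
$$\operatorname{ord}\Big(\sum a'_jb_j\Big)\le\min_j\operatorname{ord}a'_j+H\qquad(a'_j\in\mathbf L^\flat).$$
Taking $p^e$-th roots gives the same inequality for the elements $b_j^{1/p^e}$, with $H/p^e$ in place of $H$. Choose $e$ with $H/p^e<\nu/4$, and set $\alpha_j=(b_j^{1/p^e})^\sharp$.

Given the $a_j$, choose $a'_j\in\mathcal O_{\mathbf L}^\flat$ with $(a'_j)^\sharp\equiv a_j$ modulo $p$. Then $\min\operatorname{ord}a'_j<\nu/2$, and
$$\sum a_j\alpha_j\equiv\Big(\sum a'_jb_j^{1/p^e}\Big)^\sharp\pmod{p\mathcal O_{\mathbf M}}.$$
The right side has order less than $3\nu/4<1$, so the left side does too. Thus $\operatorname{ord}(c\sum a_j\alpha_j)<\nu$, and the first part of the proof applies. ∎

The next proposition records all that we need from $B$. It is essential that $g$ does not depend on $N$, and that $\sigma$ does not depend on $T$.

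**Proposition 3.2.** *There is $0\ne g\in R$ with the following property. For every $N$ there exist a finite free $T$-module $F$, an integer $n\ge\sigma\operatorname{rank}_RF>0$, elements $\beta_1,\dots,\beta_n\in F$, and $R$-linear maps $\psi_i:F\to R$ and $\theta_{ij}:T\to R$ $(1\le i,j\le n)$, such that*
$$\theta_{ij}(c)=\delta_{ij},\qquad\psi_i(z\beta_j)\equiv g\,\theta_{ij}(z)\pmod{p^NR}\quad\text{for all }z\in T .$$

*Proof.* By Theorem 2.1, some power $g$ of $g_0$ multiplies every $\alpha_j$ into the image of $T\otimes_AP$. Given $N$, choose $e$ so large that each $g\alpha_j$ is congruent modulo $p^NB$ to the image of an element $\alpha'_j$ of $F=T\otimes_AA_e$.

Consider the monomials $\mu=x_1^{a_1}\cdots x_r^{a_r}$ with all $a_i\in p^{-e}\mathbb Z\cap[0,1)$ and with $a_i<\nu/2d$ for $i\le d$. There are at least $\sigma p^{er}$ of them. They have order less than $\nu/2$, and their initial forms in the associated graded ring of $A_e$ are linearly independent over $k$. Hence a $W$-linear combination of them has order less than $\nu/2$, unless all its coefficients lie in $pW$.

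List the products $\mu\alpha_j$ as $\gamma_1,\dots,\gamma_n$, and the corresponding products $\mu\alpha'_j$ as $\beta_1,\dots,\beta_n$. Then $n\ge\sigma\tau p^{er}\ge\sigma\operatorname{rank}_RF$. Consider the map
$$\operatorname{Hom}_R(B,R)\longrightarrow R^n,\qquad\psi\longmapsto(\psi(c\gamma_j))_j .$$
By Lemma 3.1, no nonzero linear form vanishes on its image in $k^n$. So it is surjective by Nakayama's lemma.

Choose $\psi_i:B\to R$ with $\psi_i(c\gamma_j)=\delta_{ij}$, and set $\theta_{ij}(z)=\psi_i(z\gamma_j)$. Composing the $\psi_i$ with $F\to B$ gives the required maps, since $\beta_j\equiv g\gamma_j$ modulo $p^NB$. ∎

## §4. Finite generation of symbolic algebras

Let $S$ be the symbolic algebra of $D_1,\dots,D_\ell$, and let $S_+$ be its ideal of elements of positive degree. We may assume that the $D_i$ are effective. Choose $0\ne f\in R$ with $D_i\le\operatorname{div}f$ for all $i$. Choose an integer $h\ge1$ with $\ell\,v(f)/h<\nu/4$ for every $A$-order $v$. Put
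$$\gamma=\frac{\sigma}{\ell\,h^{\ell-1}}\le1,\qquad K(t)=K(t_1,\dots,t_\ell).$$

The next proposition says that a valuation which is bounded away from zero on $S_+$ must grow linearly with the degree.

**Proposition 4.1.** *Let $w$ be a real valuation of $K(t)$ that is nonnegative on $S$ and satisfies $w(p)>0$. Put $\delta=\inf\{w(s):s\in S_+\}$. Then $w(u)\ge\gamma\,|a|\,\delta$ for every $u\in S_a$.*

*Proof.* We may assume that $u\neq0$, $a\ne0$ and $\delta>0$. Write $u=u_0t^a$, and put $m=\max a_i$ and $q=hm$. Let $T$ be the integral closure of $R$ in $L=K(u_0^{1/q},f^{1/h})$, and let $c=f^{\ell/h}$. Pulling the $D_i$ back to $T$, define
$$T_e=\{z\in L:\operatorname{div}_Tz+(e\cdot D)/q\ge0\},\qquad\mathcal T=\bigoplus_{e\in\mathbb N^\ell}T_e\,t^{e/q}.$$
The ring $\mathcal T$ contains $S$, all the monomials $t^{e/q}$, and the element $y=u_0^{1/q}t^{a/q}$. Note that $y^q=u$.

Let $b\in\{0,\dots,m-1\}^\ell$. Let $\theta:T\to R$ be $R$-linear, and extend it to $L\to K$. Define a $K(t)$-linear map $\theta^b:L(t^{1/q})\to K(t)$ as follows: for $z\in L$ and $e\in\{0,\dots,q-1\}^\ell$, it sends $zt^{e/q}$ to $\theta(cz)$ if $e=b$, and to $0$ otherwise. We claim that
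$$\theta^b(\mathcal T)\subseteq S,\qquad\theta^b(y\mathcal T)\subseteq S_+ .\tag{$*$}$$

Only the degrees $e=b+qa'$ with $a'\in\mathbb N^\ell$ contribute. Since $\operatorname{div}c\ge(b\cdot D)/q$, we have $cT_e\subseteq T_{qa'}$. Also $\theta(T_{qa'})\subseteq R(a'\cdot D)$. This can be checked at the height one primes of $R$, where $a'\cdot D$ is principal. So $\theta^b(T_et^{e/q})\subseteq S_{a'}$. For the degrees occurring in $y\mathcal T$, some $e_i\ge m>b_i$, and hence $a'\ne0$. This proves $(*)$.

Take $g$ from Proposition 3.2, and choose $N$ with $w(p^N/g)\ge\delta$. Take the corresponding $F,n,\beta_j,\psi_i,\theta_{ij}$, and put $\rho=\operatorname{rank}_RF$. The $K(t)$-vector space $H=L(t^{1/q})\otimes_TF$ has dimension $\rho q^\ell$. Define $K(t)$-linear forms $\Psi_{i,b}$ on $H$ by
$$\Psi_{i,b}(\xi\otimes\beta)=g^{-1}\big(z\mapsto\psi_i(z\beta)\big)^b(\xi).$$
The map $z\mapsto\psi_i(z\beta_j)$ equals $g\theta_{ij}+p^N\theta'_{ij}$ for some $R$-linear $\theta'_{ij}:T\to R$. Therefore $(*)$ gives
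$$\Psi_{i,b}(\xi\otimes\beta_j)\in\theta_{ij}^b(\xi)+p^Ng^{-1}S\qquad(\xi\in\mathcal T).\tag{$**$}$$

Let $V$ be the valuation ring of $w$, and let $\mathfrak d$ be its proper ideal of elements of value at least $\delta$. Let $\Lambda\subseteq H$ be the $V$-span of the elements
$$y^st^{b/q}\otimes\beta_j\qquad(0\le s<q,\ \ b\in\{0,\dots,m-1\}^\ell,\ \ 1\le j\le n).$$
It is finitely generated and torsion-free, so it is free, of some rank $\rho'\le\rho q^\ell$. It is stable under $y$, because $y^q\in V$.

By $(*)$ and $(**)$, the forms $\Psi_{i,b}$ define a map $\Psi:\Lambda\to V^{nm^\ell}$ that sends $y\Lambda$ into $\mathfrak dV^{nm^\ell}$. Moreover, $\Psi_{i,b}(t^{b'/q}\otimes\beta_j)\equiv\delta_{ij}\delta_{bb'}$ modulo $\mathfrak d$, so $\Psi$ is surjective.

Choose a basis of $\Lambda$ in which $\Psi$ is a coordinate projection. The matrix of $y$ then has $nm^\ell$ rows with entries in $\mathfrak d$, so $w(\det y)\ge nm^\ell\delta$. On the other hand, $(\det y)^q=u^{\rho'}$. Hence
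$$w(u)\ \ge\ \frac{q\,nm^\ell\delta}{\rho\,q^\ell}\ \ge\ \frac{\sigma m\delta}{h^{\ell-1}}\ \ge\ \gamma|a|\delta .\qquad\blacksquare$$

We can now prove the main theorem.

**Theorem 4.2.** *Let $R$ be strongly $+$-regular. For any Weil divisors $D_1,\dots,D_\ell$, the symbolic algebra $S$ is finitely generated over $R$. When $\ell=1$, it is module-finite over its subalgebra generated in degrees at most $N_0$, where $N_0$ depends on $R$ but not on the divisor.*

*Proof.* Put $N_0=\lfloor1/\gamma\rfloor$. If $\ell=1$ this is $\lfloor1/\sigma\rfloor$, which does not depend on the divisor. Let $S'$ be the $R$-algebra generated by the $S_a$ with $|a|\le N_0$. It is an excellent domain with fraction field $K(t)$, so its normalization is module-finite. It therefore suffices to show that $S$ is integral over $S'$.

Suppose that a homogeneous $u\in S$ is not integral over $S'$. The normalization of $S'$ is graded, so $u$ is not integral over the localization of $S'$ at $\mathfrak m+S'_+$. By the valuative criterion [SH, Theorem 6.8.3], there is a discrete valuation $w_0$ dominating that localization with $w_0(u)<0$. In particular, $w_0(p)>0$.

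For $\lambda\in\mathbb R$, define a valuation of $K(t)$ by
$$w_\lambda\Big(\sum z_at^a\Big)=\min_a\big(w_0(z_at^a)+\lambda|a|\big)\qquad(z_a\in K).$$
Put
$$\lambda_0=\sup\{-w_0(s)/|a|:\ a\ne0,\ 0\ne s\in S_a\}.$$
This is positive because of $u$, and finite because $S\subseteq R[t_1/f,\dots,t_\ell/f]$. For $\lambda\ge\lambda_0$, Proposition 4.1 applies to $w_\lambda$. Write $\delta_\lambda=\inf w_\lambda(S_+)$.

By the definition of $\lambda_0$, the ratios $w_{\lambda_0}(s)/|a|$ have infimum zero. Proposition 4.1 then forces $\delta_{\lambda_0}=0$. So some homogeneous $s_0\in S_+$ has $w_{\lambda_0}(s_0)<\lambda_0$. Fix $\lambda>\lambda_0$ close enough to $\lambda_0$ that $w_\lambda(s_0)<\lambda_0$.

On $S_a$ we have $w_\lambda\ge(\lambda-\lambda_0)|a|$, and each $S_a$ is a finite $R$-module. Hence $\delta_\lambda$ is attained by some $s\in S_a$ with $a\ne0$, and $0<\delta_\lambda<\lambda_0$. Proposition 4.1 gives $\delta_\lambda\ge\gamma|a|\delta_\lambda$, so $|a|\le N_0$. But then $s\in S'$, so $w_0(s)\ge0$ and $\delta_\lambda=w_\lambda(s)\ge\lambda>\lambda_0$. This is a contradiction. ∎

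In the two corollaries, $R$ need not be complete.

**Corollary 4.3.** *Let $R$ be an excellent normal local domain of mixed characteristic with $F$-finite residue field, and suppose that $\widehat R$ is strongly $+$-regular. Then all symbolic algebras of $R$ are finitely generated.*

*In particular, let $\pi:X\to\operatorname{Spec}R$ be a small projective birational morphism with $X$ normal, and let $D$ be a $\mathbb Q$-Cartier divisor with $-D$ ample. Then the $D$-flip of $\pi$ exists.*

*Proof.* Formation of $R(D)$ commutes with completion, and finite generation descends along faithfully flat maps. The flip is $\operatorname{Proj}\bigoplus_nR(n\pi_*D)$, as in [KM, Lemma 6.2 and Corollary 6.4]. ∎

The next corollary has the same hypothesis on the closed fiber as [Ab, Theorem 3.6]. The deformation argument in its proof is that of [MS].

**Corollary 4.4.** *Let $(R_0,\mathfrak m_0)\to(R,\mathfrak m)$ be a flat local map, with $R_0$ regular of mixed characteristic and $R$ excellent with $F$-finite residue field. If $R/\mathfrak m_0R$ is Gorenstein and $F$-rational, then all symbolic algebras of $R$ are finitely generated.*

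*Proof.* We may assume that $R$ is complete. It is a normal Gorenstein domain, because the closed fiber is. Let $\mathbf z$ be a regular system of parameters of $R_0$, and let $\mathbf x$ lift a system of parameters of the fiber. Let $u$ generate the socle modulo $(\mathbf z,\mathbf x)$.

If $B$ is a big Cohen–Macaulay $R$-algebra, then $B/\mathbf zB$ is one for the fiber. Thus $u\in(\mathbf z,\mathbf x)B$ would put the image of $u$ in the tight closure of $(\mathbf x)$ in the fiber [Ho], contrary to $F$-rationality. So $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(B)$ is injective, and $(R,0)$ is BCM-regular. Now apply Proposition 2.4 and Theorem 4.2. ∎

## §5. Weak and strong regularity in mixed characteristic

We return to a complete ring $R$, no longer assumed strongly $+$-regular. Weak regularity controls modules of finite length, while splitting is tested in $E$. We must therefore find a single finite length submodule of $E$ that detects every element that fails to split.

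**Proposition 5.1.** *Suppose that $R$ is weakly BCM-regular and that its anticanonical algebra is finitely generated at every nonmaximal prime. Then $R$ is strongly $+$-regular.*

*Proof.* If $d=1$, then $(R,0)$ is BCM-regular and Proposition 2.4 applies. Assume $d\ge2$.

There is $m\ge1$ such that $I=R(-mK_R)$ satisfies $I^n=I^{(n)}$ on the punctured spectrum for all $n$. Indeed, a suitable $m$ exists at each nonmaximal prime. It works on a neighborhood of that prime, since $\bigcup_n\operatorname{Ass}R/I^n$ is finite [Br]. Finally, the punctured spectrum is quasi-compact.

Adjoin to $K$ the $m$-th roots of a set of generators of $I$. Let $Y$ be the normalization of the blowup of $I$ in the resulting field. These roots generate an ample invertible sheaf $\mathcal L$ with $\mathcal L^m=I\mathcal O_Y$.

Let $\mathfrak p\ne\mathfrak m$ be a prime containing $I$ of height at least two. It is not associated to any $\overline{I^n}$. By McAdam's theorem [SH, §5.4], the analytic spread of $I_{\mathfrak p}$ is less than $\operatorname{ht}\mathfrak p$. Consequently:

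(†) For $1\le i\le d-2$, any prime over which the fiber of $Y$ has dimension at least $i$ has height at least $i+2$.

Put $M=R^+\otimes_R\omega$. Since $\omega^mI\subseteq R$, there is a natural map $M\to H^0(Y^+,\mathcal L^{-1})$. Write $(-)^\wedge$ for derived $p$-completion. It does not change local cohomology at $\mathfrak m$, or Koszul cohomology on a system of parameters. Set
$$C=R\Gamma(Y^+,\mathcal L^{-1})^\wedge,\qquad Q=\operatorname{cone}(M^\wedge\to C).$$

We claim that $\operatorname{Ann}H^i(Q)$ has height at least $i+2$ for $-1\le i\le d-2$.

First let $i\le0$, and let $\mathfrak p$ have height at most one. Choose $\zeta\in\omega$ and $x\notin\mathfrak p$ with $x\omega\subseteq R\zeta$. Multiplication by $\zeta$ gives injections $R^+\to M$ and $\mathcal O_{Y^+}\to\mathcal L^{-1}$. Both cokernels are killed by a power of $x$; for the second, note that it is pulled back from a coherent sheaf on $Y$ supported on $V(x)$. By Theorem 2.2(1), $\widehat{R^+}\cong R\Gamma(Y^+,\mathcal O)^\wedge$. The octahedral axiom now shows that a power of $x$ kills $H^i(Q)$. So its annihilator has height at least two.

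Now let $i\ge1$, so that $H^i(Q)=H^i(C)$. Suppose that the fiber of $Y$ over $\mathfrak p$ has dimension less than $i$. There are $i$ sections of some $\mathcal L^n$, $n\ge1$, with no common zero on that fiber. They have no common zero over some neighborhood $D(x)$ of $\mathfrak p$. Their Koszul complex on $Y^+$, placed in degrees $0,\dots,i$, is
$$\mathcal K:\quad\mathcal L^{-1}\to(\mathcal L^{n-1})^{\oplus i}\to\dots\to\mathcal L^{in-1}.$$
A power of $x$ kills its cohomology sheaves, and hence kills $H^i(R\Gamma(Y^+,\mathcal K)^\wedge)$.

By Theorem 2.2(2) and derived Nakayama, $R\Gamma(Y^+,\mathcal L^a)^\wedge$ has no cohomology in positive degrees when $a\ge0$. So the terms of $\mathcal K$ after the first contribute nothing in degree $i+1$, and
$$H^i(R\Gamma(Y^+,\mathcal K)^\wedge)\longrightarrow H^i(C)$$
is surjective. Thus $\mathfrak p$ does not contain $\operatorname{Ann}H^i(C)$, and the claim follows from (†).

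By prime avoidance, choose a system of parameters $\mathbf z=z_1,\dots,z_d$ such that $z_1,\dots,z_{i+2}$ kill $H^i(Q)$ for $-1\le i\le d-2$. Put
$$C'=\tau^{\le d-2}C,\qquad Q'=\tau^{\le d-2}Q=\operatorname{cone}(M^\wedge\to C').$$
Write $H^j(\mathbf z^t;-)$ for Koszul cohomology on $z_1^t,\dots,z_d^t$. We need two facts.

(a) *The map $H^d(\mathbf z;C')\to H^d_{\mathfrak m}(C')$ is injective.* For $j<d$, the truncation triangle embeds $H^j_{\mathfrak m}(C')$ in $H^j_{\mathfrak m}(C)$, which is zero by Theorem 2.2(3). Hence $H^d(\mathbf z;C')$ is the annihilator of $(\mathbf z)$ in $H^d_{\mathfrak m}(C')$.

(b) *The transition map $H^{d-1}(\mathbf z;Q')\to H^{d-1}(\mathbf z^{d+1};Q')$ is zero.* The module $H^{d-1}(\mathbf z^t;Q')$ has a filtration compatible with the transition maps. Its $d$ factors are subquotients of
$$H^{d-1-i}(\mathbf z^t;H^i(Q)),\qquad-1\le i\le d-2 .$$
Since $z_1,\dots,z_{i+2}$ kill $H^i(Q)$, the transition from $t$ to $t+1$ on its Koszul complex factors through the Koszul complex on the other $d-i-2$ parameters. That complex vanishes in degree $d-1-i$. So each transition is zero on every factor, and the composite of $d$ transitions is zero.

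As $R$ is Cohen–Macaulay, $E$ is the increasing union of the modules $E_t=\omega/\mathbf z^t\omega$, and $\eta\in E_1$. Also $H^d(\mathbf z^t;M^\wedge)=R^+\otimes E_t$.

Suppose that $c\in R^+$ does not split. Then $c\otimes\eta\in R^+\otimes E_1$ becomes zero in $R^+\otimes E=H^d_{\mathfrak m}(M)$. By (a), it maps to zero in $H^d(\mathbf z;C')$, so it comes from $H^{d-1}(\mathbf z;Q')$. By (b), $c\otimes\eta=0$ in $R^+\otimes E_{d+1}$. The module $E_{d+1}$ does not depend on $c$.

If such elements $c$ had arbitrarily small order for some order function, Lemma 2.3 would give a perfectoid big Cohen–Macaulay $R^+$-algebra $B$ with $1\otimes\eta=0$ in $B\otimes E_{d+1}$. This contradicts the purity of $R\to B$. ∎

Theorem 4.2 supplies the finite generation needed to apply this proposition inductively.

**Theorem 5.2.** *Suppose that $\widehat{R_{\mathfrak q}}$ is weakly BCM-regular for every prime $\mathfrak q$ containing $p$, and that the anticanonical algebra of $R$ is finitely generated at every prime not containing $p$. Then $R$ is strongly $+$-regular.*

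*Proof.* For $\mathfrak q$ containing $p$, the ring $\widehat{R_{\mathfrak q}}$ is a complete normal local domain of mixed characteristic with $F$-finite residue field. We show by induction on $\operatorname{ht}\mathfrak q$ that it is strongly $+$-regular.

The anticanonical algebra of $R$ is finitely generated at every prime $\mathfrak p\subsetneq\mathfrak q$. This holds by hypothesis if $p\notin\mathfrak p$, and by induction and Corollary 4.3 if $p\in\mathfrak p$. The anticanonical algebra of $\widehat{R_{\mathfrak q}}$ is obtained from that of $R$ by base change. Each nonmaximal prime of $\widehat{R_{\mathfrak q}}$ lies over such a $\mathfrak p$. So Proposition 5.1 applies to $\widehat{R_{\mathfrak q}}$. Taking $\mathfrak q=\mathfrak m$ finishes the proof. ∎
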